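\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title{Locally tree-like regular expanders are Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $d\geq 3$, every $d$-regular graph on $n$ vertices with spectral gap $\gamma$ and girth at least $C_d\log(\gamma^{-1}\log n)$ has a Hamilton cycle. Short cycles are allowed if they are far apart. In particular, cubic expanders of girth $C\log\log n$ are Hamiltonian. We deduce that a connected vertex-transitive graph of degree $d$ and diameter $D$ is Hamiltonian if its girth is at least $C'_d\log D$. This applies to the classical Ramanujan graphs of every degree and to the Cayley graph generated by two random permutations.
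\end{abstract}

\section{Introduction}
Let $G$ be a graph of bounded average degree. The sharp results on the longest cycle of such a graph usually assume that $G$ is random. Anastos and Frieze \cite{AF} found the scaling limit of the length of the longest cycle in $G(n,c/n)$ for large $c$, and Anastos \cite{An} extended this to $c\geq 20$. The central step in both papers is to prove that a sparse, expanding and locally tree-like subgraph is Hamiltonian. The argument in \cite{An} uses minimum degree $4$, which makes P\'osa rotations expand, and a reserve of random edges, which closes the cycle. That paper ends by suggesting that degree $3$ should be enough. For regular graphs, Robinson and Wormald \cite{RW1,RW2} proved by an analysis of variance that a random $d$-regular graph is Hamiltonian w.h.p.\footnote{That is, with probability tending to $1$ as the number of vertices tends to infinity.} for every $d\geq 3$. Their proof does not apply to any given graph.

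It is natural to ask which properties of a sparse random graph force the Hamilton cycle. Krivelevich and Sudakov \cite{KS} conjectured that a $d$-regular graph is Hamiltonian if its nontrivial eigenvalues have absolute value at most $d/C$, where $C$ is a large constant. After progress by Glock, Munh\'a Correia and Sudakov \cite{GMS}, this was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}. Regular graphs of large degree with much weaker expansion were studied by Letzter, Methuku and Sudakov \cite{LMS} and by Brada\v{c} and Janzer \cite{BJ}. As far as we know, no result of this kind applies to small degrees, and in particular to cubic graphs. We give one for every $d\geq 3$.

For $0<\gamma\leq 1$, a connected $d$-regular graph is a \emph{$\gamma$-expander} if every eigenvalue $\lambda\neq\pm d$ of its adjacency matrix satisfies $|\lambda|\leq(1-\gamma)d$. Thus bipartite graphs are allowed. For an integer $g$, a graph is \emph{$g$-tangle-free} if every ball of radius $g$ spans at most one cycle. This holds whenever the girth exceeds $2g+1$.

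\begin{theorem}\label{thm:main}
For every $d\geq 3$ there exists $C=C(d)$ such that the following holds. Let $G$ be a $d$-regular $\gamma$-expander on $n$ vertices that is $g$-tangle-free for some
$$g\geq C\log(\gamma^{-1}\log n).$$
Then $G$ is Hamiltonian.
\end{theorem}

The gap $\gamma$ may tend to $0$. For example, logarithmic girth allows $\gamma=n^{-\epsilon}$ for a small $\epsilon>0$. A random $d$-regular graph w.h.p. satisfies the hypotheses with $\gamma$ constant and $g=\Omega(\log n)$, see \cite{Bor,Fr}. So Theorem \ref{thm:main} contains the theorem of Robinson and Wormald, and derives it from two properties that can be checked in polynomial time.

A well-known problem going back to Lov\'asz asks whether all but finitely many connected vertex-transitive graphs are Hamiltonian. Theorem \ref{thm:main} gives the following cases.

\begin{theorem}\label{thm:trans}
Let $d\geq 3$.
\begin{itemize}
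\item[(a)] There exists $C'=C'(d)$ such that every connected vertex-transitive graph of degree $d$, diameter $D$ and girth at least $C'\log D$ is Hamiltonian.
\item[(b)] All but finitely many of the $d$-regular Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS} and of Morgenstern \cite{Mor} are Hamiltonian.
\item[(c)] Let $a,b$ be independent uniform elements of $S_k$, or of $SL_2(\mathbb{F}_p)$. Then w.h.p. the Cayley graph of $\langle a,b\rangle$ with generators $a^{\pm1},b^{\pm 1}$ is Hamiltonian.
\end{itemize}
\end{theorem}

For sufficiently large $d$, the non-bipartite case of (b) follows from \cite{DMMPS}.

\medskip
\textbf{Proof of Theorem \ref{thm:trans}:} For (a) we may assume that $D\geq 2$. Let $G'$ be the graph itself if it is bipartite, and its bipartite double cover otherwise. Then $G'$ is vertex-transitive of diameter at most $3D+1$. By \cite{BS}, a set $S$ of at most half of its vertices has $\Omega(|S|/D)$ neighbors outside $S$. The spectrum of $G'$ is symmetric and contains that of the original graph. So Cheeger's inequality shows that the latter is a $\gamma$-expander with $\gamma=\Omega_d(D^{-2})$. As $\log n=O_d(D)$, Theorem \ref{thm:main} applies.

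The graphs in (b) have $\gamma=1-2\sqrt{d-1}/d$ and girth $\Omega_d(\log n)$. Part (c) follows from (a). Indeed, for $S_k$ the girth is w.h.p. $\Omega(k^{1/3})$ \cite{Eb} and the diameter is $k^{O(1)}$ \cite{BH}. For $SL_2(\mathbb{F}_p)$ both are w.h.p. of order $\log p$ \cite{BG,GHSSV}. \qed

\medskip
The proof of Theorem \ref{thm:main} uses no rotations. We embed in $G$ a sparse absorber $W$, together with a set of terminals. It turns any cover of the other vertices by paths between terminals into a Hamilton cycle. To find such a cover, we round a fractional $2$-factor at random along trails that end at terminals. The main point is that the outcome at a vertex depends only on a random set of $(\gamma^{-1}\log n)^{O(1)}$ vertices, and this set is very unlikely to span a cycle. Hence the rounding can be analysed on a tree, and the local lemma removes all cycles at once.

Several ingredients have earlier sources. Absorption is due to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} and flexible matching templates to Montgomery \cite{Mon}. Switching networks were embedded in expanders in \cite{HMMP} and \cite{DMMPS}. Random walks and the local lemma were used for routing by Broder, Frieze and Upfal \cite{BFU}. Halving along trails is the Euler partition method of edge coloring \cite{Al,Ga}.

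In Section \ref{sec:straight} we show how to embed well separated paths in $G$. We build the absorber in Section \ref{sec:abs}, where Theorem \ref{thm:main} is reduced to the existence of the path cover. The fractional $2$-factor is constructed in Section \ref{sec:frac} and rounded in Section \ref{sec:round}.

\section{Preliminaries and Notation}
From now on $G=(V,E)$ is as in Theorem \ref{thm:main}, logarithms are natural, and
$$\Lambda=\gamma^{-1}\log n .$$
We may assume that $g=\lceil C\log\Lambda\rceil$. Implicit constants may depend on $d$ but not on $C$, which is chosen last. We write $e_H(A)$ and $e_H(A,B)$ for the number of edges of $H$ inside $A$ and between $A$ and $B$. If $G$ is bipartite, a vertex set is \emph{balanced} if it has equally many vertices in the two classes.

A walk is \emph{non-backtracking} if it never traverses an edge twice in a row. A graph is \emph{branching} if it has minimum degree at least $2$ and no two adjacent vertices of degree $2$. In a graph with at most one cycle, a non-backtracking walk is determined by its ends, its length and its direction around the cycle. This gives the following.

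\begin{observation}\label{obs:growth}
Let $1\leq t\leq g$. Two vertices of $G$ are joined by at most two non-backtracking walks of length $t$. In a branching subgraph of $G$, every directed edge starts at least $2^{t/2-1}$ non-backtracking walks of length $t$, so every ball of radius $t$ has at least $2^{t/2-2}$ vertices.
\end{observation}

In particular, by increasing $C$ we may assume that $n$ and $\Lambda$ are large. We use the Lov\'asz local lemma in the following form. It follows from the general form \cite[Lemma 5.1.1]{AS} by giving each event $A$ the weight $2\Pr(A)$.

\begin{lemma}\label{lem:LLL}
Consider independent random variables and finitely many events, each determined by at most $N$ of the variables. Suppose that for every variable, the probabilities of the events that involve it sum to at most $1/(4N)$. Then with positive probability none of the events occurs.
\end{lemma}

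We fix $F$, $H$ and the blocks given by the next lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:blocks}
$G$ has a $2$-factor $F$ and a spanning subgraph $H\supseteq F$, where $H=G$ if $d=3$ and $H$ is $4$-regular if $d\geq 4$. Moreover, there is a nonempty family of disjoint vertex sets, called \emph{blocks}, such that:
\begin{itemize}
\item[(a)] for every block $B$ the graph $H[B]$ is branching, and $e_H(A,B\setminus A)\geq |A|/(20\Lambda)$ for all $A\subseteq B$ with $|A|\leq |B|/2$;
\item[(b)] $e_H(A,V\setminus A)\geq |A|/2$ for every set $A$ that meets no block.
\end{itemize}
\end{lemma}

A walk is \emph{alternating} if its edges lie alternately in and outside $F$. Such a walk is non-backtracking.

\section{Straight subgraphs}\label{sec:straight}
Call a cycle \emph{short} if its length is at most $g/2$. For $2\leq r\leq g/2$, a subgraph $X$ of $G$ is \emph{$r$-straight} if it contains all short cycles, and all non-backtracking walks of length at most $r$ with both ends in $V(X)$. In particular $X$ is induced. An edge \emph{leaves} $X$ if it has exactly one end in $V(X)$.

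\begin{observation}\label{obs:straight}
The union of the short cycles is $(g/2)$-straight. If $X$ is $r$-straight then the following hold.
\begin{itemize}
\item[(a)] The non-backtracking walks of length at most $r/2$ that start in $X$ along a leaving edge end at distinct vertices outside $X$. Thus they are shortest paths from $X$, and they form disjoint trees, one \emph{hanging} from each leaving edge.
\item[(b)] If $r\geq 4$, adding any set of leaving edges to $X$ gives an $(r-2)$-straight graph.
\item[(c)] $X$ remains $r$-straight if we add a vertex at distance more than $r$ from $X$, or delete a component with no short cycle.
\end{itemize}
\end{observation}
\begin{proof}
A walk violating the first statement would give two cycles in a ball of radius $g$. If two walks in (a) had the same end, we could remove their common final part and join them to a walk that violates straightness. For (b), take a non-backtracking walk of length at most $r-2$ between vertices of the new graph. At each end outside $X$, remove the pendant edge if the walk uses it there, and append it otherwise. The result lies in $X$, so nothing was appended. For (c), note that a closed non-backtracking walk of positive length at most $r$ contains a short cycle.
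\end{proof}

\begin{lemma}\label{lem:link}
There exists $C_1=C_1(d)$ such that the following holds for every integer $r\geq\log\Lambda$. Let $X$ be $C_1r$-straight. Let $(e_i,e_i')$, $i\in I$, be pairs of edges that leave $X$ from $2|I|$ distinct vertices, with $e_i\in F$ if and only if $e_i'\in F$. If $G$ is bipartite, assume that $e_i$ and $e'_i$ leave $X$ from different classes. Then there are alternating paths $P_i$ of length $O(\Lambda)$, with first edge $e_i$ and last edge $e_i'$, whose interiors are disjoint from each other and from $X$, such that $X\cup\bigcup_iP_i$ is $r$-straight.
\end{lemma}
\begin{proof}
Consider the Markov chain on $V\times\{0,1\}$ that moves from $(v,0)$ to $(u,1)$ along a uniform edge $vu\in F$, and from $(v,1)$ to $(u,0)$ along a uniform edge $vu\notin F$. Its matrix $P$ is doubly stochastic, and both the chain and its time reversal trace random alternating walks. The possible transitions form an orientation of the bipartite double cover of $G$, and each has probability at least $1/d$. Let $\Omega$ be a component of this cover. If $f:\Omega\to\mathbb{R}$ has mean $0$ then
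$$\|f\|^2-\langle f,Pf\rangle=\frac12\sum_{\alpha,\beta}P(\alpha,\beta)(f(\alpha)-f(\beta))^2\geq\frac{\gamma}{2}\|f\|^2 .$$
Hence $\|\frac12(f+Pf)\|^2\leq(1-\gamma/4)\|f\|^2$. Put $L=\lceil16\Lambda\rceil$ and $R=(\frac12(\mathrm{Id}+P))^L$. Then all entries of $R$ and $R^3$ on $\Omega$ lie between $1/(2|\Omega|)$ and $2/|\Omega|$.

We choose the walks $P_i$ independently. Start in the state reached after leaving $X$ along $e_i$, and run the chain for three stretches with independent $Bin(L,1/2)$ lengths. Condition on ending in the state from which $e_i'$ leads into $X$. By assumption, these two states lie in the same $\Omega$. Adding $e_i$ and $e_i'$ gives $P_i$.

The \emph{free walk} of a leaving edge $e$ is the unconditioned random alternating walk of length $3L+1$ that leaves $X$ along $e$. Suppose we delete the interior of one stretch of $P_i$. What remains is an initial and a final part. By the bounds on $R$ and $R^3$, their joint law is at most $4$ times the law of the corresponding initial parts of independent free walks of $e_i$ and $e_i'$. Any two positions on $P_i$ survive one of the three deletions. So, when bounding an event witnessed by at most two positions, we may replace $P_i$ by these two free walks at the cost of a factor $12$.

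Let $C_1=7C_0$ for a large integer $C_0$, and let $s=C_0r$. By straightness each $P_i$ has length more than $7s$. A position on $P_i$ is \emph{far} if it is at least $s$ steps from both ends. The bad events are:
\begin{itemize}
\item[(i)] a position at least $3s$ steps from both ends of $P_i$ is within distance $2s$ of $X$;
\item[(ii)] two far positions that are at least $s$ steps apart on $P_i$ are within distance $r$;
\item[(iii)] a far position on $P_i$ and one on $P_j$, $j\neq i$, are within distance $r$.
\end{itemize}

By Observation \ref{obs:straight}(a), a free walk is at distance $3s$ from $X$ after $3s$ steps. Inside a hanging tree it cannot turn back once it moves away from $X$. So to return to distance $2s$, it must at some time follow, for $s$ steps, the unique shortest path to $X$ from a vertex at distance $3s$. It has two choices at every second step. Thus (i) has probability $O(\Lambda2^{-s/2})$.

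By Observation \ref{obs:growth}, whatever its past, a free walk is at a given vertex $s$ steps later with probability $O(2^{-s/2})$. Thus (ii) has probability $O(\Lambda^2d^r2^{-s/2})$.

At time $s$ the free walks of different edges lie in disjoint trees. So the sum of all their distributions is $O(2^{-s/2})$ at every state. As $P$ is doubly stochastic, this remains true at later times. Hence the expected number of walks $P_j$ with a far position at a given vertex is $O(\Lambda2^{-s/2})$. For fixed $i$, the probabilities in (iii) therefore sum to $O(\Lambda^2d^r2^{-s/2})$. Since $\Lambda\leq e^r$, for large $C_0$ Lemma \ref{lem:LLL} with $N=2$ gives walks that avoid all bad events.

Now take a non-backtracking walk $Z$ of length at most $r$, possibly $0$, each of whose ends is a vertex of $X$ or an interior position on some $P_i$. Suppose first that both ends are far. Then they lie on the same $P_i$, fewer than $s$ steps apart. Far positions are at distance at least $s$ from $X$, so both $Z$ and the piece of $P_i$ between its ends avoid $X$. As $X$ contains all short cycles, $Z$ is equal to this piece. In the remaining case both ends are within distance $2s$ of $X$. Then they lie in the union of $X$ with the first and last $2s$ edges of the walks $P_i$. By Observation \ref{obs:straight} these pieces lie in different hanging trees, and the union is $3s$-straight. So distinct positions are distinct vertices, and $X\cup\bigcup_iP_i$ is $r$-straight.
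\end{proof}

\begin{corollary}\label{cor:link}
Let $r\geq\log\Lambda$ be an integer and let $X$ be $2C_1r$-straight. Any disjoint pairs of edges leaving $X$ can be joined, outside $X$, by internally disjoint \emph{links} of length $O(\Lambda)$, so that the resulting graph is $r$-straight. A link is a path, or a cycle if its two edges leave the same vertex. If $G$ is not bipartite, the parity of the length of each link can be prescribed.
\end{corollary}
\begin{proof}
Extend each edge to a pendant path of length $1$ or $2$ and add these paths to $X$. Apply Lemma \ref{lem:link} to edges of $F$ leaving the new leaves. It gives paths of odd length. We choose the pendant lengths to get the required parity or, if $G$ is bipartite, to put paired leaves in different classes.
\end{proof}

\section{Constructing the absorber}\label{sec:abs}
\begin{notation}
Let $r_3=\lceil20\log\Lambda\rceil$, let $r_i=2C_1r_{i+1}$ for $i=2,1,0$, and let $K=\lceil\Lambda^4d^{r_0+3}\rceil$.
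\end{notation}
Note that $r_0=O(\log\Lambda)$ and $K=\Lambda^{O(1)}$. By Observation \ref{obs:growth}, every block has at least $K$ vertices.

\begin{lemma}\label{lem:abs}
There exist an $r_2$-straight subgraph $W$, a set $T\subseteq V\setminus V(W)$ of \emph{terminals}, and for each $v\in T$ a \emph{terminal edge} $vw_v\in F$ with $w_v\in V(W)$, such that:
\begin{itemize}
\item[(a)] terminals are pairwise at distance more than $r_0$, and $|T\cap B|\geq|B|/K$ for every block $B$;
\item[(b)] $|T|$ is even, and if $G$ is bipartite then $T$ and $V(W)$ are balanced;
\item[(c)] if the vertices of $G-V(W)$ can be covered by disjoint paths of $G-V(W)$, each with two distinct ends in $T$, then $G$ is Hamiltonian.
\end{itemize}
\end{lemma}

Theorem \ref{thm:main} follows from Lemma \ref{lem:abs} and the next theorem, whose proof takes up Sections \ref{sec:frac} and \ref{sec:round}.

\begin{theorem}\label{thm:cover}
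For $W$ and $T$ as in Lemma \ref{lem:abs}, a cover as in part (c) exists.
\end{theorem}

The absorber is built on the following template.

\begin{lemma}\label{lem:template}
For every even $m\geq2$ there is a graph $\Gamma$ of maximum degree at most $3$ and even order $O(m\log m)$, with $m$ marked vertices of degree $1$, such that $\Gamma-S$ has a perfect matching for every set $S$ of marked vertices of even size. There is also a bipartite such graph, with $m/2$ marked vertices in each class, for which this holds for every balanced $S$.
\end{lemma}
\begin{proof}
Take a Bene\v{s} network with between $m$ and $2m$ inputs \cite[Section 3.2]{Le}. This is an acyclic digraph of order $O(m\log m)$ with in- and out-degrees at most $2$. In it, any set of inputs is joined to any equally large set of outputs by vertex-disjoint paths. Replace every vertex $v$ by an edge $v^-v^+$, and every arc $uv$ by an edge $u^+v^-$. Mark $v^-$ for $m/2$ inputs and $v^+$ for $m/2$ outputs. If $S$ is balanced, switching the matching $\{v^-v^+\}$ along the disjoint paths gives a perfect matching of $\Gamma-S$. This is the bipartite version.

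For the first version, add $\lfloor m/4\rfloor$ disjoint edges between vertices $v^-$ of unmarked inputs, and do the same for the vertices $v^+$ of unmarked outputs. Any even set $S$ becomes balanced after adding to it the ends of some of these edges, and we put those edges in the matching.
\end{proof}

\textbf{Proof of Lemma \ref{lem:abs}:}
\emph{Terminals.} At most $1\%$ of the vertices of a block $B$ are within distance $r_0+2$ of a short cycle. Indeed, each short cycle accounts for at most $gd^{r_0+3}$ such vertices. If one of them lies in $B$, then the ball of radius $\lfloor g/8\rfloor$ around it in $H[B]$ has at least $2^{g/16-3}$ vertices, and balls belonging to different cycles are disjoint. The same holds with $V$ in place of $B$.

Among the other vertices of $B$ take $2\lfloor|B|/K\rfloor$ disjoint groups of size $\lceil K/10\rceil$. If $G$ is bipartite, take half of the groups in each class. This is possible because the degrees in $H[B]$ lie between $2$ and $4$, so each class contains at least a quarter of $B$. Choose a uniform vertex from each group of each block. As $10d^{r_0+3}/K\leq1/8$, Lemma \ref{lem:LLL} gives a choice with all distances larger than $r_0+2$. Let $T$ be the chosen set, let $m=|T|\leq2n/K$, and let $w_v$ be an $F$-neighbor of $v\in T$.

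\emph{First round.} Let $\Gamma$ be given by Lemma \ref{lem:template}, using the bipartite version if $G$ is bipartite. Place its marked vertices at the vertices $w_v$. Greedily place its other vertices, and $\lfloor m\Lambda^3\rfloor$ spare vertices, at distance more than $r_0$ from all earlier ones and from the short cycles. If $G$ is bipartite, respect the bipartition of $\Gamma$. At most $2m\Lambda^3d^{r_0+1}+n/100<n/2$ vertices are ever excluded, so this succeeds. The placed vertices and the short cycles form an $r_0$-straight graph.

Use Corollary \ref{cor:link} to realise each edge of $\Gamma$ by a link of odd length, and to put an even cycle through each spare vertex. Here and below we never choose a terminal edge as an end edge of a link. The result is $r_1$-straight. It contains a subdivision $\Gamma'$ of $\Gamma$, which has the same matching property because the links are odd.

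If a vertex of $\Gamma'$ has degree $j$, counting its terminal edge if it has one, choose $3-j$ other edges of $G$ at it and call them \emph{ports}. The number of ports is $3|V(\Gamma')|-2|E(\Gamma')|-m$, which is even. Denote it by $2q$, so that $q=O(m\Lambda^2)$. Split the ports into $q$ pairs, with the two ports of each pair at different vertices. Keep $q-1$ of the even cycles and delete the others.

\emph{Second round.} We turn each remaining even cycle $z_0z_1\dots z_{2k-1}$ into a \emph{switch} by linking $z_i$ to $z_{2k-i}$ for $2\leq i\leq k-1$. These links and the edges $z_0z_1,z_2z_3,\dots,z_{2k-2}z_{2k-1}$ form two paths: the edge $\alpha=z_0z_1$, and a path $\beta$ from $z_{2k-1}$ to $z_k$. The links and the other perfect matching of the cycle also form two paths on the same vertices, one from $z_0$ to $z_{2k-1}$ and one from $z_1$ to $z_k$. Hence, if $\alpha$ and $\beta$ lie on different cycles of a $2$-factor, changing the matching merges these two cycles.

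Let $\alpha_i,\beta_i$ be the two paths of the $i$-th switch. For $1\leq i\leq q$, use further links to form a path $A_i$ whose end edges are the $i$-th pair of ports. We make $A_i$ pass through $\beta_{i-1}$ if $i>1$, and through $\alpha_i$ if $i<q$. In addition, $A_1$ passes through every short cycle, using all but one of its edges. All links of this round come from one application of Corollary \ref{cor:link}. Let $W$ be the resulting $r_2$-straight graph. It is induced and contains no terminal edge, so it is disjoint from $T$.

\emph{Absorption.} Let $S$ be a set of marked vertices as in Lemma \ref{lem:template}. Let $W_S$ consist of the paths $A_i$ and of $\Gamma'$ minus a perfect matching of $\Gamma'-S$. In $W_S$ the marked vertices outside $S$ have degree $1$, and all other vertices of $W$ have degree $2$. Taking $S$ to be the set of all marked vertices shows that $W$ has a $2$-factor. So $V(W)$ is balanced if $G$ is bipartite. We have now shown (a) and (b).

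Given a cover as in (c), let $S$ be the set of those $w_v$ for which $v$ is not an end of a path. Then $|S|$ is even. If $G$ is bipartite then $V\setminus V(W)$ is balanced, hence so is the set of ends, and hence so is $S$. The cover, the terminal edges at its ends and $W_S$ together form a $2$-factor of $G$.

Every cycle of this $2$-factor meets $\Gamma'$. A vertex of $\Gamma'$ with no port is joined in the $2$-factor to a subdividing vertex, which has a port. So every cycle contains some $A_i$. For $i=1,\dots,q-1$ in turn, change the $i$-th switch if $\alpha_i$ and $\beta_i$ lie on different cycles. Each change merges two cycles, and after step $i$ the vertices of $A_1,\dots,A_{i+1}$ lie on one cycle. We end with a Hamilton cycle. \qed

\section{A fractional 2-factor outside the absorber}\label{sec:frac}
We define values $x_e\in[0,1]$ on the edges of $G-V(W)$ and on the terminal edges, with sum $2$ at every vertex outside $W$. Values that are not specified are $0$. We also define an $r_3$-straight graph $X\supseteq W$ disjoint from $T$, and a partition of $V\setminus V(W)$ into small trees, called \emph{nodes}. A node will be either \emph{regular}, and disjoint from $X$, or \emph{irregular}, and contained in $X$.

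\medskip
\emph{The case $d\geq4$.} Give value $1/2$ to the terminal edges and to the edges of $H-V(W)$. The sum is then $2$ everywhere, except at the outer ends $y$ of the non-terminal edges of $H$ that leave $W$, where it is $3/2$. There are $4|V(W)|-2e_H(V(W))-|T|$ such vertices. By Lemma \ref{lem:abs}(b) this number is even, and they form a balanced set if $G$ is bipartite.

Add these leaving edges to $W$, and at each $y$ choose a further edge that is not in $F$. Pair up the chosen edges and join them by Lemma \ref{lem:link}. Let $X$ be the resulting $r_3$-straight graph. Along each new path, add $1/2$ on the edges outside $F$ and subtract $1/2$ on the edges of $F$. Now all sums are $2$ and all values lie in $\{0,\frac12,1\}$. The irregular nodes are the edges whose value was increased. The regular nodes are the single vertices outside $X$.

\medskip
\emph{The case $d=3$.} For every non-terminal edge $wy$ leaving $W$, add to $W$ this edge and the binary tree of depth $2$ that continues from $y$. Let $X$ be the result. These trees on seven vertices are the irregular nodes. In each of them, give value $1$ to the two edges at $y$, and value $1/2$ to the other four edges.

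There are $3|V(W)|-2|E(W)|-|T|$ such trees, so $|V(X)|$ is even. If $G$ is bipartite, their roots $y$ form a balanced set by Lemma \ref{lem:abs}(b), and so $V(X)$ is balanced. Hence the edges of the perfect matching $M=E\setminus F$ that leave $X$ can be paired up and joined by Lemma \ref{lem:link}. Switching $M$ along these paths gives a perfect matching $M'$ of $G-V(X)$. We do not add the paths to $X$. The regular nodes are the edges of $M'$, and they get value $1/2$. All other edges with an end outside $X$ get value $3/4$. Again all sums are $2$.

\medskip
In both cases, let $Q$ be obtained from the edges of positive value by contracting every node. We regard the terminal edges as half-edges of $Q$. Since $X$ is induced and $W$ contains all short cycles, we have the following.

\begin{observation}\label{obs:Q}
A regular node has exactly four edges in $Q$, and an irregular node has at most eight. Every edge of $Q$ meets a regular node, and every node has at most one terminal edge. Nodes have diameter at most $4$, so $Q$ has girth more than $g/10$.
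\end{observation}

The next lemma will be used to show that trails in $Q$ soon reach a terminal.

\begin{lemma}\label{lem:iso}
Let $h=1/(\Lambda^2K)$. If $U\subseteq V\setminus(V(X)\cup T)$ and $U'=V\setminus(V(X)\cup U)$, then $e_H(U,U')\geq h|U|$.
\end{lemma}
\begin{proof}
Put $b=e_H(U,U')$. For a block $B$, put $b_B=e_H(U\cap B,U'\cap B)$, and let $A$ be the smaller of $U\cap B$ and $U'\cap B$. By Observations \ref{obs:growth} and \ref{obs:straight}(a), from every edge of $H[B]$ that leaves $X$ there hangs a subtree of $H[B]-V(X)$ with at least $2^{r_3/4-2}\geq\Lambda^2$ vertices. These subtrees are disjoint. If the edge ends in $A$, then its subtree either lies in $A$ or contains an edge counted by $b_B$. Therefore
\begin{equation}\label{eq:trees}
e_H(A,V(X)\cap B)\leq b_B+|A|/\Lambda^2 .
\end{equation}
By Lemma \ref{lem:blocks}(a), $|A|/(20\Lambda)\leq2b_B+|A|/\Lambda^2$, and so $|A|\leq80\Lambda b_B$. As $|U'\cap B|\geq|T\cap B|\geq|B|/K$, we have $|U\cap B|\leq K|A|$. Thus the set $U_1$ of vertices of $U$ that lie in blocks satisfies $|U_1|\leq80\Lambda Kb$.

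The proof of \eqref{eq:trees}, applied to all of $H$, gives $e_H(U,V(X))\leq b+|U|/\Lambda^2$. By Lemma \ref{lem:blocks}(b),
$$|U\setminus U_1|/2\leq b+4|U_1|+e_H(U,V(X))\leq2b+4|U_1|+|U|/\Lambda^2 .$$
It follows that $|U|=O(\Lambda Kb)$.
\end{proof}

\section{Proof of Theorem \ref{thm:cover}}\label{sec:round}

\subsection{The rounding procedure}
We round $x$ in two stages. Stage $1$ is skipped if $d\geq4$.

\emph{Stage 1.} Here $d=3$, so all edges of $Q$ have value $3/4$. At every regular node choose one of the three pairings of its four edges, uniformly and independently. At an irregular node, pair the two edges of $Q$ at each leaf. Join paired edges by the path between them inside the node. This splits the edges of $Q$ into walks in $G$, which we call \emph{$1$-trails}. The inner edge of a regular node is traversed twice or not at all. Along each $1$-trail add $+1/4$ and $-1/4$ alternately, choosing one of the two ways to do so by a random sign. All values are now in $\{0,\frac12,1\}$.

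\emph{Stage 2.} Every vertex outside $W$ has $0$, $2$ or $4$ edges of value $1/2$. Pair them uniformly and independently; there is a choice only if $d\geq4$. This splits these edges into \emph{$2$-trails}. Along each $2$-trail add $+1/2$ and $-1/2$ alternately, again according to a random sign.

Both stages preserve the sum at every vertex outside $W$. So at the end each such vertex has exactly two edges of value $1$. These edges form the \emph{$3$-trails}. A trail of any kind can end only at terminal edges. Thus it suffices to find an outcome with no closed $3$-trail.

The \emph{state} of an edge of $Q$ is the list of its values after each stage. The \emph{configuration} at a node consists of its pairings and of the values, after each stage, of all edges that meet it.

\subsection{Rounding on a tree}
Let $\tilde Q$ be the universal cover of a component of $Q$. Each of its nodes carries a copy of the corresponding tree and terminal edge. In this subsection we run the procedure on $\tilde Q$, with independent pairings at all nodes and an independent uniform sign for every trail, finite or not.

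Root $\tilde Q$ at any node. Every trail follows a path of $\tilde Q$, so we may choose its sign at its node closest to the root. Thus the configurations can be generated outwards from the root. Given the configurations on a subtree containing the root, the branches outside it are independent. The law of each branch depends only on the state of the edge by which it is entered. Every possible state of an edge has probability at least $1/4$. A configuration at a regular node is determined by one pairing and at most four signs, so every possible one has probability at least $p=1/48$.

\begin{lemma}\label{lem:turn}
Let $a,b$ be distinct edges at a regular node, and let $\sigma$ be a possible state of $a$ in which $a$ lies on a $j$-trail. With probability at least $p$, the edge $a$ has state $\sigma$ and its $j$-trail continues along $b$.
\end{lemma}
\begin{proof}
It suffices to exhibit one such configuration. Let $d\geq4$. For $j=2$, pair $a$ with $b$. For $j=3$, put them in different pairs and round both up.

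Let $d=3$. Write the node as $uv$, with edges $a,a'$ at $u$ and $c,c'$ at $v$. By symmetry we may assume that $b\in\{a',c\}$. For $j=1$, pair $a$ with $b$. For $j=2,3$ we use two outcomes of Stage 1.
\begin{itemize}
\item[(I)] With the pairing $aa'|cc'$, the edge $uv$ keeps value $1/2$. Each pair gets the values $1/2$ and $1$, in any order we wish.
\item[(II)] With the pairing $ac|a'c'$, we can give $uv$ value $1$ and the other four edges value $1/2$.
\end{itemize}
If $j=2$, then $a$ has value $1/2$ after Stage 1. Its $2$-trail continues along $a'$ in (II), and along $c$ in (I) when $c$ gets value $1/2$. Its sign can then be chosen to give the state $\sigma$.

Let $j=3$, so that $a$ has final value $1$. If $a$ has value $1/2$ after Stage 1, use (I) for $b=a'$. For $b=c$, use (II) and round $c$ up. If $a$ has value $1$ after Stage 1, use (I) with $c$ of value $1$. Then $a',uv,c'$ lie on a $2$-trail, and its two signs send the $3$-trail through $a$ along $a'$ and along $c$ respectively.
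\end{proof}

\begin{lemma}\label{lem:length}
Condition on the state of an edge of $\tilde Q$, and follow a $j$-trail from this edge in a given direction. The probability that it continues for more than $k$ edges of $\tilde Q$ is $O(\sqrt n)\,e^{-\Omega(h^2k)}$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of pairs $(\vec e,\sigma)$, where $\vec e$ is a directed non-terminal edge of $Q$ and $\sigma$ is a possible state in which $e$ lies on a $j$-trail. Let $\pi(\vec e,\sigma)\in[1/4,1]$ be the probability of this state. Projected to $Q$, the trail is a Markov chain on $\Sigma$ that is killed at the terminal edges. Let $P$ be its matrix.

For $\alpha,\beta\in\Sigma$, the number $q(\alpha,\beta)=\pi(\alpha)P(\alpha,\beta)$ is the probability that a $j$-trail passes through a node from $\alpha$ to $\beta$. Represent all terminal edges by one extra element $\dagger$, and define $q(\alpha,\dagger)$ and $q(\dagger,\alpha)$ as the analogous probabilities. Then
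$$\sum_\beta q(\alpha,\beta)=\sum_\beta q(\beta,\alpha)=\pi(\alpha)\qquad(\alpha\in\Sigma).$$

Let $S\subseteq\Sigma$, and let $\bar S$ be the set of directed edges that occur in $S$. Call a regular node \emph{full} if all eight directed edges at it are in $\bar S$, and \emph{mixed} if some but not all are. Let $\mu$ be the number of mixed nodes. Full nodes contain no terminal, and an edge from a full node to a regular node ends at a full or mixed node. So by Lemma \ref{lem:iso} there are at most $4\mu/h$ full nodes. By Observation \ref{obs:Q}, $|S|=O(\mu/h)$.

The possible passages from incoming to outgoing edges at a regular node form $K_{4,4}$ minus a perfect matching, which is connected. So at every mixed node some passage has exactly one of its two edges in $\bar S$. Apply Lemma \ref{lem:turn} to this edge, with a state that puts it in $S$. Summing over mixed nodes, and taking complements in $\Sigma\cup\{\dagger\}$,
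$$q(S,S^c)+q(S^c,S)\geq p\mu=\Omega(h\,\pi(S)).$$

For $f:\Sigma\to\mathbb{R}$ put $f(\dagger)=0$, and apply this to the level sets of $f^2$. With norms in $L^2(\pi)$, the Cauchy--Schwarz inequality gives
$$\Omega(h)\|f\|^2\leq\sum_{\alpha,\beta}q(\alpha,\beta)|f(\alpha)^2-f(\beta)^2|\leq2\|f\|\big(2\|f\|^2-2\langle f,Pf\rangle\big)^{1/2}.$$
Thus $\langle f,Pf\rangle\leq(1-\Omega(h^2))\|f\|^2$. Since $\|P\|\leq1$, the lazy chain $\frac12(\mathrm{Id}+P)$ has norm at most $1-\Omega(h^2)$. It survives at least as long as the original chain, and $\pi(\Sigma)=O(n)$. The lemma follows.
\end{proof}

\begin{notation}
For a node $u$ of $\tilde Q$ let $D_0(u)=\{u\}$, and let $D_{k+1}(u)$ be the set of nodes on the trails, of all kinds, that meet $D_k(u)$. A set of nodes \emph{collides} if two of them project to the same node of $Q$.
\end{notation}

The set $D_k(u)$ is a subtree, and $v\in D_k(u)$ if and only if $u\in D_k(v)$. Moreover, $v\in D_k(u)$ if and only if the path from $u$ to $v$ splits into at most $k$ pieces, each followed by a trail. This event is determined by the configurations at the nodes of that path other than $v$.

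\begin{lemma}\label{lem:cluster}
Uniformly in $u$, we have $\E|D_6(u)|^3\leq\Lambda^{O(1)}$ and
$$\Pr(D_6(u)\text{ collides})\leq\Lambda^{O(1)}e^{-\Omega(g)} .$$
\end{lemma}
\begin{proof}
Root $\tilde Q$ at $u$ and write $D_k=D_k(u)$. For a subtree $A$, the event $D_k=A$ is determined by the configurations on $A$. Given $D_k$ and its configurations, $D_{k+1}$ is obtained by following at most $24|D_k|$ trails outwards. By Lemma \ref{lem:length}, each of their lengths has conditional $L^3$-norm $O(h^{-2}\log n)=\Lambda^{O(1)}$. Minkowski's inequality gives $\E|D_{k+1}|^3\leq\Lambda^{O(1)}\E|D_k|^3$, which proves the first claim.

Let $t=\lfloor g/30\rfloor$. By Observation \ref{obs:Q}, distinct nodes with the same projection are at distance more than $3t$. Suppose $y,z\in D_6$ are two such nodes. One of them, say $z$, is more than $t$ steps below their last common ancestor. Let $z'$ be the ancestor of $z$ at distance $t$. Then $z'\in D_6$, and $y$ is not in the subtree rooted at $z'$.

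Now fix $y$ and $z'$ with $y$ outside this subtree. There is at most one candidate for $z$, since two candidates would be within distance $2t$. The event $y,z'\in D_6$ is determined by the configurations outside the subtree, and we condition on these. If $z\in D_6$, then some $\lfloor t/6\rfloor$ consecutive edges of the path from $z'$ to $z$ are followed by one trail. At least every second node of this path is regular. By Lemma \ref{lem:turn}, a trail leaves a regular node along any prescribed edge with conditional probability at most $1-p$. So $z\in D_6$ has conditional probability at most $3t(1-p)^{t/12-2}$. Summing over $y$ and $z'$ gives
$$\Pr(D_6\text{ collides})\leq3t(1-p)^{t/12-2}\,\E|D_6|^2,$$
and the second claim follows from the first.
\end{proof}

\subsection{Returning to \texorpdfstring{$G$}{G}}
Fix an integer $N=\Lambda^{O(1)}$ with $N\geq8\,\E|D_6(u)|^3$ for all $u$. Call a set of nodes of a cover \emph{bad} if it collides or has more than $N$ elements. By Lemma \ref{lem:cluster}, if $C$ is large enough then
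\begin{equation}\label{eq:bad}
\E\big(|D_6(u)|\,\mathbb{I}(D_6(u)\text{ is bad})\big)\leq\frac{\E|D_6(u)|^3}{N^2}+N\Lambda^{O(1)}e^{-\Omega(g)}\leq\frac1{4N}.
\end{equation}

To every node $w$ of $Q$ attach an independent variable $\xi_w$. It consists of the random pairings at $w$ and of two uniform signs, one for each stage. Fix an order of the nodes. A $1$-trail or $2$-trail that joins two terminal edges takes its sign from the earlier of its two end nodes, and this sign gives the direction of the change on that terminal edge. Distinct trails thus use distinct signs. We will not need a rule for closed trails.

The \emph{exploration from a node $u$} follows the $3$-trails through $u$ to their ends, one node at a time and in a fixed order. To learn how the $j$-trails pass through a node $w$, it first reads $\xi_w$. It then recursively follows all $i$-trails through $w$ with $i<j$ to their ends, which reveals their signs. The exploration stops and \emph{fails} if it is about to visit an $(N+1)$-st node, or if the edges it has traversed are about to form a cycle in $Q$.

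Suppose that no exploration fails. Then all trails join terminal edges, so both stages are well defined on all of $Q$, and no $3$-trail is closed. Deleting the terminal edges from the $3$-trails leaves the cover required by Theorem \ref{thm:cover}.

It remains to show that this happens with positive probability. For each $u$, split the event that the exploration from $u$ fails according to the list of variables read and their values. Each of the resulting events is determined by at most $N$ variables. The probabilities of those that involve $\xi_w$ sum to
$$\eta_w=\sum_u\Pr(\text{the exploration from $u$ reads $\xi_w$ and fails}).$$

Fix a lift $\tilde u$ of $u$. Until it fails, the exploration from $u$ runs on a tree, and it uses fresh pairings at each new node and a fresh sign for each new trail. So it can be coupled with the same exploration from $\tilde u$ in $\tilde Q$. The latter stays inside $D_3(\tilde u)$. Under this coupling, if the exploration from $u$ reads $\xi_w$ and fails, then $D_3(\tilde u)$ is bad and contains a lift of $w$.

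The deck transformations of $\tilde Q$ preserve the law of the rounding, and they act freely and transitively on the lifts of each node. So instead of fixing a lift of $u$ and summing over the lifts of $w$, we may fix a lift $\tilde w$ of $w$ and sum over the lifts of $u$. This gives
$$\eta_w\leq\sum_{\tilde u\in V(\tilde Q)}\Pr\big(\tilde w\in D_3(\tilde u)\text{ and }D_3(\tilde u)\text{ is bad}\big).$$
If $\tilde w\in D_3(\tilde u)$ then $\tilde u\in D_3(\tilde u)\subseteq D_6(\tilde w)$, and a superset of a bad set is bad. So \eqref{eq:bad} gives $\eta_w\leq1/(4N)$. By Lemma \ref{lem:LLL}, with positive probability no exploration fails. This proves Theorem \ref{thm:cover}, and hence Theorem \ref{thm:main}. \qed

\section{Concluding Remarks}
We have shown that expansion and a locally tree-like structure force a Hamilton cycle in a regular graph of any fixed degree $d\geq3$. The constant $C$ in Theorem \ref{thm:main} cannot be made arbitrarily small. To see this, take two copies of a connected cubic graph of logarithmic girth, subdivide one edge in each, and join the two new vertices. The result is cubic, has girth $\Omega(\log n)$, and has a bridge. Like every connected cubic graph, it is a $\gamma$-expander with $\gamma=n^{-O(1)}$.

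For constant $\gamma$ we need $g$ of order $\log\log n$, and we believe that a large constant depending on $d$ and $\gamma$ suffices. The term $\log n$ enters through the lengths of the links and of the trails. It would also be interesting to assume only an upper bound on the second eigenvalue, which would include graphs that are very nearly bipartite, and to treat irregular graphs.

\appendix
\section{Proof of Lemma \ref{lem:blocks}}\label{app}
\begin{proof}
By Petersen's theorem, a regular graph of even degree splits into $2$-factors. So $F$ and $H$ exist if $d$ is even, and for odd $d$ it suffices to find a perfect matching. By Tutte's theorem, a $(d-1)$-edge-connected $d$-regular graph of even order has one.

Suppose that $S$ is a nonempty set with $|S|\leq n/2$ and $e_G(S,V\setminus S)\leq d-2$. We may assume that $G[S]$ is connected, and clearly $|S|\geq2$. The spectral gap gives $e_G(S,V\setminus S)\geq\gamma d|S|/2$, so $|S|\leq2/\gamma$. If $|S|\leq g$ then $G[S]$ has at most one cycle, so at least $(d-2)|S|>d-2$ edges leave $S$, a contradiction. If $|S|>g$, put $t=\lfloor g/2\rfloor$. Of the $|S|d(d-1)^{t-1}$ non-backtracking walks of length $t$ that start in $S$, at most $t(d-2)(d-1)^{t-1}$ leave it. So some vertex starts at least $2^{t-1}$ such walks inside $S$. By Observation \ref{obs:growth}, $|S|\geq2^{t-2}>2/\gamma$, again a contradiction.

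We now find the blocks. If $d=3$, take $V$ as the only block. Then (a) follows from the spectral gap. For $d\geq4$ we use a density argument in the style of Koml\'os and Szemer\'edi \cite{KSz}. Let $\psi(s)=1+\log s/(20\log n)$. As long as the unused vertices contain a nonempty set $A$ with $e_H(A)\geq7|A|/4$, take as the next block a nonempty set $B$ of unused vertices that maximizes
$$\rho=\frac{e_H(B)}{|B|\,\psi(|B|)} .$$
Then $\rho\geq(7/4)/1.05=5/3$. At least one block is chosen, as $e_H(V)=2n$. When the process stops, every set $A$ of unused vertices has $e_H(A,V\setminus A)=4|A|-2e_H(A)\geq|A|/2$. This is (b).

Let $A$ be a nonempty subset of a block $B$. By maximality, $e_H(B\setminus A)\leq\rho|B\setminus A|\psi(|B|)$. So $A$ meets at least $\rho|A|\psi(|B|)\geq5|A|/3$ edges of $H[B]$. Taking $|A|=1$ and $|A|=2$ shows that $H[B]$ is branching. Also $e_H(A)\leq\rho|A|\psi(|A|)$. Hence for $|A|\leq|B|/2$,
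$$e_H(A,B\setminus A)\geq\rho|A|\big(\psi(|B|)-\psi(|A|)\big)\geq\frac53\cdot\frac{\log2}{20\log n}|A|\geq\frac{|A|}{20\Lambda},$$
which proves (a).
\end{proof}

\end{document}
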